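\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[a4paper]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\pow}{pow}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cone}{cone}
\theoremstyle{plain}
\newtheorem{satz}{Theorem}
\newtheorem{lem}[satz]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[satz]{Definition}
\newtheorem{defiLemma}[satz]{Lemma and Definition}
\theoremstyle{remark}
\newtheorem{bem}[satz]{Remark}

\title{Uniform Limits of Embedded Isothermic Nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
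\maketitle

\section{Abstract}

We ask which closed shapes can be approximated by discrete isothermic nets. We prove that a smooth closed surface in $\R^3$ is isothermic whenever it is a uniform limit of embedded isothermic Delaunay nets with mesh size tending to zero. Nothing is assumed about the convergence of normals, the aspect ratios of faces, the areas or the valences. The theorem covers isothermic checkerboard patterns, circular isothermic nets, S-isothermic nets and isothermic triangulations.

The same method gives a rigidity theorem for smooth surfaces: among closed embedded surfaces, the isothermic ones form a closed set in the $C^0$ topology. Both results rest on the fact that the energy of an isothermic stress is a linking number. For nets, its positivity is a Hodge--Riemann inequality for a four-dimensional polytope.

\section{Introduction}

Isothermic surfaces have been discretized by circular nets \cite{BP}, by nets of spheres \cite{BHS,BS}, by triangulations \cite{LP}, and by the checkerboard patterns of Dellinger \cite{Del}, see also \cite{AT}. Each of these definitions raises two questions. Can isothermic surfaces be approximated by the nets? Can anything else be approximated by them? Results on the first question include \cite{BHS} for minimal surfaces and \cite{BM} for analytic isothermic patches. This paper is about the second question, which decides whether the discrete condition restricts the shape of a mesh at all.

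If nets converge with sufficiently many difference quotients, a Taylor expansion identifies the limit. But a mesh can be close to a surface while its normals and its area are far off, as the lantern of Schwarz shows. Being isothermic is a condition of fourth order on a surface, so there is no evident reason why it should survive such a limit. For planar circle packings, Rodin and Sullivan \cite{RS} obtain conformal limits by first proving a bound on the distortion. For smooth isothermic immersions, Rivi\`ere \cite{Riv} shows that weak limits are isothermic if the total curvature and the conformal class stay bounded. We know of no result for isothermic surfaces, discrete or smooth, that needs only the convergence of positions.

We prove such a result for closed embedded surfaces (Theorem \ref{Thm:Main}). For nets, embeddedness is supplemented by the empty sphere condition of Delaunay. Without this condition the theorem is false (Remark \ref{Rem:Jessen}).

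An isothermic surface carries a trace-free equilibrium stress \cite{Smy}, and Lam and Pinkall \cite{LP} made this property the basis of their discretization. An isothermic checkerboard pattern also carries such a stress, on the edges of its control net. The forces and moments of the stress form cycles on the surface. We show that the linking number of these cycles is positive and controls the stress in a weak norm. Linking numbers do not notice small wrinkles, so this control survives uniform convergence.

Comparing an energy with a linking number is an idea from the theory of helicity \cite{AK}. In the discrete case we use McMullen's Hodge--Riemann relations \cite{McM,Tim}, a theorem of Izmestiev \cite{Izm}, and the displacement rule for intersection numbers \cite{Bet,FS,McW}. That rule is also used in \cite{Links} to relate products of stresses to linking numbers.

\section{Closed isothermic nets}

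\subsection{Preliminaries}

All surfaces are closed, connected and embedded in $\R^3$. Homology has real coefficients. We use the global notion of an isothermic surface, as in \cite{BPP,Riv}.

\begin{defi}
A smooth surface with second fundamental form $\II$ is \emph{isothermic} if it carries a symmetric tangential tensor field $\sigma\not\equiv0$ with
\begin{align}\label{Eq:Smooth}
\tr\sigma=0,\qquad \dv\sigma=0,\qquad \ip{\sigma}{\II}=0.
\end{align}
We call the solutions of \eqref{Eq:Smooth} \emph{isothermic stresses}.
\end{defi}

The first two equations say that $\sigma$ is the imaginary part of a holomorphic quadratic differential. Away from its zeros we can write this differential as $(dx+i\,dy)^2$. The third equation then says that $x,y$ are conformal curvature line coordinates.

A \emph{net} is a polyhedral surface $N$ together with a graph of straight edges that divides $N$ into faces. Every vertex $f_i$, $i\in V$, is the center of a sphere with squared radius $r_i^2\in\R$. We write
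\[
h_i=\tfrac12(|f_i|^2-r_i^2),\qquad \pow_i(c)=|c-f_i|^2-r_i^2=|c|^2-2(\ip{c}{f_i}-h_i).
\]

\begin{defi}\label{Defi:Nets}
A net is \emph{isothermic} if it is of one of the following types. The functions $\omega$ and $\mu$ are real functions on unoriented edges and are not identically zero.
\begin{enumerate}[label=(\alph*)]
\item \emph{Control net of a checkerboard pattern.} The graph is bipartite, the faces are skew quadrilaterals, neighboring spheres are orthogonal, and at every vertex
\[
\textstyle\sum_j\omega_{ij}=0,\qquad \sum_j\omega_{ij}f_j=0.
\]
\item \emph{Net with planar faces.} The faces are strictly convex planar polygons, $h$ is affine on the vertices of each face, and along the oriented boundary of every face
\[
\textstyle\sum\mu_{ij}(f_j-f_i)=0,\qquad \sum\mu_{ij}\,f_i\times f_j=0.
\]
\item \emph{Triangulation.} The faces are triangles, all radii are zero, and at every vertex
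\[
\textstyle\sum_j\omega_{ij}(f_j-f_i)=0,\qquad \sum_j\omega_{ij}|f_j-f_i|^2=0.
\]
\end{enumerate}
\end{defi}

\begin{bem}
Type (a) is the global form of the definition in \cite{Del}. The spheres are a M\"obius representation. Suppose that the four neighbors of each vertex $i$ are coplanar and no three of them are collinear. They satisfy an affine dependency with coefficients $k^i_j$, unique up to a factor. The multiplicative one-form of \cite{Del} has the value $-k^i_j/k^i_l$ on the segment from the midpoint of $ij$ to the midpoint of $il$. So on a simply connected domain it is closed, which is the Koenigs condition, exactly if the factors can be chosen such that $k^i_j=k^j_i$. This common value is $\omega_{ij}$. On a closed surface we require $\omega$ and the radii to be single valued.

In type (b), the first equation says that $df^*=\mu\,df$ locally defines a parallel net. The second says that corresponding faces have mixed area zero. So $f^*$ is the Christoffel dual \cite{BPW}. This type contains the circular isothermic nets, where $r=0$, and the S-isothermic nets \cite{BS}, provided that their faces are convex. Type (c) is the definition of \cite{LP}.
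\end{bem}

\begin{defi}
The \emph{elements} of a net are its edges for types (a) and (c), and its faces for type (b). We identify them with their vertex sets. A net is \emph{Delaunay of mesh size $\eps$} if $|r_i^2|\le\eps^2$ for all $i$, and for every element $I$ there is a point $c_I$ such that
\begin{itemize}
\item $|c_I-f_i|\le\eps$ for $i\in I$,
\item the function $i\mapsto\pow_i(c_I)$ on $V$ attains its minimum exactly on $I$.
\end{itemize}
\end{defi}

For $r=0$ this means that every element lies on a small sphere with all other vertices outside. For checkerboard patterns there is a simple criterion.

\begin{lem}\label{Lem:Delaunay}
Consider a net of type (a) with positive squared radii. Suppose that $|f_i-f_j|^2>r_i^2+r_j^2$ for non-adjacent vertices of different color, and $|f_i-f_j|^2>|r_i^2-r_j^2|$ for distinct vertices of the same color. Then the net is Delaunay, with the largest edge length as mesh size.
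\end{lem}

\begin{proof}
The interior of an edge $ij$ contains a point $c$ with $\pow_i(c)=\pow_j(c)$. Let $l\ne j$ have the color of $j$. The affine function $\pow_l-\pow_j$ is positive at $f_j$ and nonnegative at $f_i$, hence positive at $c$. The other color is treated in the same way.
\end{proof}

A rhombic lattice with equal spheres satisfies these inequalities, whatever the aspect ratio of its rectangles. Closed examples of type (b) are obtained by sampling a torus of revolution finely and evenly along meridians and parallels. If $\varrho$ is the distance to the axis, then $\mu_{ij}=1/(\varrho_i\varrho_j)$ on meridians and $\mu_{ij}=-1/(\varrho_i\varrho_j)$ on parallels.

\subsection{The limit theorem}

Let $M$ be a smooth surface. For small $\delta$ we denote by $U_\delta$ its open $\delta$-neighborhood and by $\pi:U_\delta\to M$ the nearest point projection.

\begin{defi}
Surfaces $N_k$ \emph{converge} to $M$ if $N_k\subset U_{\delta_k}$ with $\delta_k\to0$, and $\pi:N_k\to M$ is a homotopy equivalence.
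\end{defi}

This holds for large $k$ if the $N_k$ are the images of embeddings $M\to\R^3$ that converge uniformly to the inclusion. The projection need not be injective on $N_k$.

\begin{satz}[Limit theorem]\label{Thm:Main}
Let $N_k$ converge to the smooth surface $M$. Suppose that either
\begin{enumerate}[label=(\roman*)]
\item the $N_k$ are isothermic Delaunay nets of mesh size $\eps_k\to0$, or
\item the $N_k$ are smooth isothermic surfaces.
\end{enumerate}
Then $M$ is isothermic. Its isothermic stress is unique up to a factor. After multiplication by suitable nonzero numbers, the periods of $N_k$ converge to the nonzero periods of this stress.
\end{satz}

Periods are defined in the next section. The proof is completed in Section \ref{Sec:Proof}.

\begin{bem}\label{Rem:Jessen}
The Delaunay condition cannot be omitted from (i). Jessen's icosahedron is inscribed in a sphere and carries an equilibrium stress, so it is of type (c) \cite{LP}. Take any triangulated surface and attach a tiny copy of this icosahedron along one of its equilateral faces. Remove that face and extend the stress by zero. In this way every surface is a limit of embedded isothermic triangulations.
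\end{bem}

\section{Stresses and periods}

\begin{defiLemma}\label{Lem:Stress}
Every isothermic net carries an edge function $\omega\not\equiv0$ with
\begin{align}\label{Eq:Stress}
\sum_j\omega_{ij}(f_j-f_i)=0,\qquad \sum_j\omega_{ij}(h_j-h_i)=0\qquad\text{for all }i\in V.
\end{align}
For type (b) we first triangulate the faces by diagonals, in an arbitrary way. We call $\omega$ the \emph{isothermic stress} of the net.
\end{defiLemma}

\begin{proof}
For type (a), orthogonality reads $h_j=\ip{f_i}{f_j}-h_i$, which is affine in $f_j$. For type (c) we use $h_j-h_i=\frac12|f_j-f_i|^2+\ip{f_i}{f_j-f_i}$.

For type (b), mark one end of every edge. Let $F$ be a face. For each edge $ij$ of its oriented boundary, place the load $\mu_{ij}(f_j-f_i)$ at the marked end. These loads lie in the plane of $F$, and their total force and moment vanish. So there is a function $\omega^F$ on the edges of the triangulated polygon such that $\sum_j\omega^F_{ij}(f_j-f_i)$ is the load at $i$. To find it, resolve the load at a vertex of valence two, remove that vertex, and continue.

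Put $\omega=\sum_F\omega^F$. The two faces at an edge traverse it in opposite directions, so their loads cancel. This gives the first equation. Since $h$ is affine on each face, the same cancellation gives the second.

Suppose that $\omega=0$. Then $\omega^F$ vanishes on diagonals. The two sides at a corner are linearly independent. At the unmarked end of a side $e$ we thus find $\omega^F_e=0$, and at the marked end $\mu_e=0$. This contradicts $\mu\not\equiv0$.
\end{proof}

From now on a \emph{tensor field} is a smooth field of symmetric $3\times3$ matrices. A \emph{strain} is a tensor field of the form $\df Y=\frac12(\nabla Y+\nabla Y^T)$, and $\odot$ is the symmetrized tensor product. As in Regge calculus \cite{Chr}, we evaluate a tensor field $t$ on a segment $e=ij$ by
\[
t_e=\int_0^1t\big((1-s)f_i+sf_j\big)(f_j-f_i,f_j-f_i)\,ds.
\]
Smooth and discrete stresses act on tensor fields by
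\[
\sigma[t]=\int_N\ip{\sigma}{t}\,dA,\qquad \omega[t]=\sum_e\omega_et_e.
\]
Both vanish on strains. For $\sigma$ this follows from \eqref{Eq:Smooth} by splitting $Y$ into its tangential and normal parts. For $\omega$ it follows from $(\df Y)_e=\ip{Y(f_j)-Y(f_i)}{f_j-f_i}$ and the first equation in \eqref{Eq:Stress}.

Let $X_1,X_2,X_3$ be the standard basis of $\R^3$, and let $X_{a+3}(x)=X_a\times x$. These six fields have zero strain. For vectors $u$ at $x$ and $u'$ at $y$ they satisfy
\begin{align}\label{Eq:Pluecker}
\sum_{a=1}^3\Big(\ip{X_a}{u}\ip{X_{a+3}(y)}{u'}+\ip{X_{a+3}(x)}{u}\ip{X_a}{u'}\Big)=\det(x-y,u,u').
\end{align}

\begin{defiLemma}
Let $S$ be a smooth or discrete isothermic stress on $N$. For $a=1,\dots,6$ the current $\alpha\mapsto S[X_a\odot\alpha]$ is a cycle in $N$. Its class is denoted by $p_a\in H_1(N)$. We call $p=(p_1,\dots,p_6)$ the \emph{periods} of $S$.
\end{defiLemma}

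\begin{proof}
For every function $\psi$, the tensor field $X_a\odot d\psi=\df(\psi X_a)$ is a strain.
\end{proof}

For a net, the cycle is $\sum_{ij}\omega_{ij}\ip{X_a}{f_j-f_i}\,[ij]$, where the inner product is constant along the edge. For type (b) the periods do not depend on the triangulation, because two choices of $\omega^F$ differ by an equilibrium stress inside the disk $F$. For a smooth surface, $p_1,p_2,p_3$ are, up to sign, Poincar\'e dual to the translational periods of the Christoffel dual.

We use the linking number $\lk(z,z')=\frac1{4\pi}\int_z\int_{z'}\det(x-y,dx,dy)/|x-y|^3$. The Seifert form of $N$ is $\theta(z,z')=\lk(z,z'_+)$, where $z'_+$ is the cycle $z'$ pushed off to the outside.

\begin{defi}
The \emph{linking number} of a stress with periods $p$ is
\[
W(p)=\sum_{a=1}^3\big(\theta(p_a,p_{a+3})+\theta(p_{a+3},p_a)\big).
\]
\end{defi}

\begin{lem}\label{Lem:Seifert}
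If $N\subset U_\delta$ and $\pi:N\to M$ is a homotopy equivalence, then $\pi_*$ preserves the Seifert form.
\end{lem}

\begin{proof}
The surface $N$ generates $H_2(\overline U_\delta)$. So it cuts $\overline U_\delta$ into an outer part $U_+$ and an inner part $U_-$, each containing one boundary component. Let $g$ be the genus. Both spaces $H_1(U_\pm)$ map onto $H_1(\overline U_\delta)$, and by the Mayer--Vietoris sequence their dimensions add up to at most $4g$. Hence both maps are isomorphisms. It follows that $z'_+$ is homologous in $U_+\setminus N$ to the copy of $\pi(z')$ on the outer boundary of $U_\delta$. Also $z$ is homologous to $\pi(z)$ in $U_\delta$. Performing these two replacements in turn does not change the linking number.
\end{proof}

\section{Positivity of the linking number}

\begin{satz}\label{Thm:Positive}
A nonzero isothermic stress on a smooth surface has $W(p)>0$, and so does the isothermic stress of a Delaunay net. In particular $p\neq0$. In the smooth case
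\begin{align}\label{Eq:Energy}
W(p)=\frac1{4\pi}\int_N\int_N\frac{\ip{\sigma(x)}{\sigma(y)}}{|x-y|}\,dA(x)\,dA(y).
\end{align}
\end{satz}

\subsection{Smooth surfaces}

\begin{proof}[Proof of Theorem \ref{Thm:Positive} for smooth surfaces]
Write $\sigma=\sigma(x)=\sum\lambda\,u\otimes u$ and $\sigma'=\sigma(y)=\sum\lambda'\,u'\otimes u'$ in orthonormal eigenbases. We push off by $\iota(y)=y+sn(y)$, where $n$ is the outer normal and $s>0$ is small. By \eqref{Eq:Pluecker},
\[
4\pi W(p)=\int_N\int_N\sum\lambda\lambda'\,\frac{\det(x-y,u,u')\,\det(x-\iota(y),u,d\iota(u'))}{|x-\iota(y)|^3}.
\]
Put $z=x-y$. Since $|z|\le2|x-\iota(y)|$, the integrand is $O(1/|z|)$ uniformly in $s$. We may therefore let $s\to0$. As $\sigma$ and $\sigma'$ are trace-free, expanding the Gram determinant gives
\[
\sum\lambda\lambda'\det(z,u,u')^2=2\ip{\sigma z}{\sigma'z}-|z|^2\ip{\sigma}{\sigma'}.
\]
With $z\otimes z/|z|^3=\Id/|z|-\nabla^2|z|$, the limiting integrand becomes
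\[
\frac{\ip{\sigma}{\sigma'}}{|z|}-2\ip{\sigma}{\df Y},\qquad Y(x)=\sigma'\,\frac{x-y}{|x-y|}.
\]
For fixed $y$, the field $Y$ is bounded and its gradient is $O(1/|z|)$. Cutting it off near $y$ shows that $\sigma[\df Y]=0$. This proves \eqref{Eq:Energy}. The right side is the Newtonian energy of a nonzero measure, so it is positive.
\end{proof}

\subsection{A polytope associated to a net}\label{Sec:Polytope}

Consider a Delaunay net and a cube $K=[-R,R]^3$ that contains all points $c_I$ in its interior. We allow ourselves to add finitely many spheres with new centers, provided that the minimum of the power at each $c_I$ is still attained exactly on $I$. Old and new spheres are called \emph{sites}. Put
\[
u(c)=\max_i\big(\ip{c}{f_i}-h_i\big),\qquad C_i=\{c\in K: u(c)=\ip{c}{f_i}-h_i\}.
\]
The $C_i$ are the cells of the power diagram. We discard sites whose cell has no interior. No vertex of the net is discarded: it is an extreme point of an element $I$, so its cell has interior points near $c_I$.

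For $h_0>\max_Ku$ we define the four-dimensional polytope
\[
P=\{(c,\gamma): c\in K,\ -h_0\le\gamma\le-u(c)\}.
\]
It has one facet for each site, with outer normal $v_i=(f_i,1)$ and support number $h_i$. It also has six walls with support number $R$, and a floor with support number $h_0$.

A small generic change of the support numbers gives a simple polytope $P'$ whose normal fan refines that of $P$. Facets meet in $P'$ only if they meet in $P$. Near $(c_I,-u(c_I))$ only the inequalities of $I$ matter. So the two facets of a Delaunay edge still meet. For a Delaunay face, the changes of the $h_i$ induce a triangulation by their lower convex hull, and the three facets of each triangle meet. We use this triangulation in Lemma \ref{Lem:Stress}. Then $\omega_{ij}\ne0$ only if the facets $i$ and $j$ meet in $P'$.

Let $A=A^0\oplus\dots\oplus A^4$ be the algebra of $P'$, with its degree map $\deg:A^4\to\R$, see Theorem \ref{Thm:McMullen}. It has generators $x_i$ for the sites, $y_1^\pm,y_2^\pm,y_3^\pm$ for the walls, and $x_0$ for the floor. Among its relations are
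\begin{align}\label{Eq:Relations}
x_0=\sum_ix_i,\qquad y_m^-=y_m^++\sum_i\ip{X_m}{f_i}\,x_i,\qquad x_0x_i=0,\qquad y_m^+y_m^-=0.
\end{align}
For $e=ij$ we write $x_e=x_ix_j$. Let $L\in A^1$ be the sum of all generators, weighted by the support numbers of the unperturbed polytope $P$.

\begin{lem}\label{Lem:HR}
The form $\deg(b^2)$ is positive definite on $\{b\in A^2:Lb=0\}$. It is positive semidefinite on
\[
\mathcal B=\{b\in A^2:\ bx_0=0,\ \deg(bLx_i)=0\text{ for all sites }i\}.
\]
\end{lem}

\begin{proof}
The form $\deg(L^2\xi\xi')$ on $A^1$ is twice the Hessian of the volume at $P$, taken modulo translations. It is nondegenerate by Theorem \ref{Thm:Izmestiev}. Hence $L$ is injective on $A^1$, and $\deg(b^2)$ is nondegenerate on $LA^1$ and on its orthogonal complement $\ker L$. Let $L'$ belong to $P'$ and put $L_s=(1-s)L+sL'$. For $0<s\le1$, Theorem \ref{Thm:McMullen} shows that the form is positive definite on $\ker L_s=(L_sA^1)^\perp$. These spaces converge to $\ker L$ as $s\to0$. On $\ker L$ the form is thus semidefinite and nondegenerate, so it is definite.

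Now let $b\in\mathcal B$ and put $z_m=x_0y_m^+$. By \eqref{Eq:Relations} we have $z_m=x_0y_m^-$ and $x_0^2=0$. The number $\deg(z_mLy_l^+)$ equals $2R$ for $l\ne m$ and $0$ for $l=m$. This matrix is invertible. So there is a combination $z$ of the $z_m$ with $\deg((b-z)Ly_l^+)=0$ for all $l$. We also have $\deg((b-z)Lx_i)=0$. Since the $x_i$ and $y_l^+$ span $A^1$, it follows that $L(b-z)=0$. Finally $bz=z^2=0$ gives $\deg(b^2)=\deg((b-z)^2)\ge0$.
\end{proof}

\begin{lem}\label{Lem:Class}
There is a nonzero $a\in\mathcal B$ with $La=0$ and $\deg(ax_e)=\omega_e$ for all pairs $e$ of distinct sites, where $\omega$ is extended by zero. It satisfies $\deg(a^2)=W(p)$.
\end{lem}

\begin{proof}
Define a linear function on quadratic polynomials by $x_ix_j\mapsto\omega_{ij}$ and $x_i^2\mapsto-\sum_j\omega_{ij}$, and by zero on monomials that contain a wall or the floor. By the first equation in \eqref{Eq:Stress} and the choice of the triangulation, it vanishes on the relations of $A$. So it equals $\deg(a\,\cdot\,)$ for some $a\neq0$ with $ax_0=0$. The second equation in \eqref{Eq:Stress} says that $La=0$.

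Choose $w_0\in\R^3$ such that $(w_0,0)$ is not in the span of any three normals $v_i$. Apply Theorem \ref{Thm:Displacement} with a generic $w$ close to $(w_0,0)$. For edges $e=ij$ and $e'=lm$ put
\[
d(e,e')=\det(f_i-f_l,\,f_j-f_i,\,f_m-f_l)=\pm\det(v_i,v_j,v_l,v_m).
\]
If $d(e,e')\ne0$, then $w\in\cone(e)-\cone(e')$ holds exactly if $x-y$ is a positive multiple of $w_0$ for some $x\in e$ and $y\in e'$. In this case we say that $e$ passes over $e'$. We obtain
\begin{align}\label{Eq:Crossings}
\deg(a^2)=\sum_{e\text{ over }e'}\omega_e\,\omega_{e'}\,|d(e,e')|.
\end{align}

We compute $W(p)$ by counting crossings in the same direction, with a small push-off in general position. By \eqref{Eq:Pluecker}, the pair $(e,e')$ contributes $\omega_e\omega_{e'}d(e,e')$ times the signed number of crossings of $e$ over $e'_+$. Coplanar pairs contribute nothing. This includes equal edges and edges with a common vertex. The projections of two skew edges are disjoint or cross transversally at interior points, so the push-off does not change their signed count. The sign of a crossing is the sign of $d(e,e')$. Hence $W(p)$ equals the right side of \eqref{Eq:Crossings}.
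\end{proof}

Lemmas \ref{Lem:HR} and \ref{Lem:Class} prove Theorem \ref{Thm:Positive} for nets.

\section{An estimate for the periods}

We return to the sequence $N_k$ of Theorem \ref{Thm:Main}. Using $\pi_*$, we regard its periods $p^k$ as elements of $H_1(M)^6$. Let $\alpha_1,\dots,\alpha_6$ be closed one-forms on $M$, pulled back to a neighborhood by $\pi$. They define a linear function on $H_1(M)^6$ and a tensor field,
\begin{align}\label{Eq:Test}
\ell(p)=\sum_{a=1}^6\int_{p_a}\alpha_a,\qquad t^\alpha=\sum_{a=1}^6X_a\odot\alpha_a.
\end{align}
A stress $S$ near $M$ with periods $p$ has $S[t^\alpha]=\ell(p)$. On every ball in its domain, $t^\alpha$ is a strain.

\begin{satz}\label{Thm:Estimate}
There is a universal constant $C$ with the following property. Let $t$ be a compactly supported tensor field that equals $t^\alpha+\df Y+\varphi\,\Id$ near $M$, for a smooth vector field $Y$ and a smooth function $\varphi$. Then
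\[
\limsup_{k\to\infty}\frac{\ell(p^k)^2}{W(p^k)}\le C\int_{\R^3}|\nabla t|^2.
\]
\end{satz}

For smooth surfaces this is immediate. For large $k$ we have $\ell(p^k)=\sigma_k[t]$, and \eqref{Eq:Energy} is the square of the norm dual to $\|\nabla t\|_{L^2}$. For nets we have no control over the geometry near $M$. We will therefore move the computation to a regular lattice that fills the rest of space.

\subsection{Filling space with a lattice}

Let $\Lambda$ be the body-centered cubic lattice of covolume one. Its Voronoi cells are truncated octahedra, and exactly four of them meet at each vertex. Fix a cube $K$ with $M$ in its interior and write $\eps=\eps_k$. To the spheres of $N_k$ we add the points of $\eps\Lambda$ whose distance from all vertices exceeds $3\eps$, as spheres of radius zero. Only finitely many of them have a cell in $K$. They have power greater than $4\eps^2$ at $c_I$, while the vertices of $I$ have power at most $2\eps^2$. So Section \ref{Sec:Polytope} applies.

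Every point of $K$ is within $O(\eps)$ of a site. Hence each cell $C_i$ lies within $O(\eps)$ of $f_i$. The gradients of the convex functions $u=u_k$ are therefore bounded on $K$, and
\begin{align}\label{Eq:Paraboloid}
u_k(c)\to\tfrac12|c|^2\qquad\text{uniformly on }K.
\end{align}
For a tensor field $t$ we define
\[
b(t)=\sum_et_ex_e\in A^2,\qquad \rho_i(t)=\deg\big(b(t)Lx_i\big),
\]
where $e$ runs over the unordered pairs of distinct sites.

\begin{lem}\label{Lem:Lattice}
There are a symmetric bilinear form $B$ on compactly supported tensor fields, a homogeneous second order differential operator $D$ with constant coefficients, and a constant $C_0$, all depending only on $\Lambda$, such that
\begin{align}\label{Eq:BD}
|B(t,t)|\le C_0\int|\nabla t|^2,\qquad B(t,\varphi\,\Id)=\int\varphi\,Dt,\qquad D(\varphi\,\Id)=2\Delta\varphi.
\end{align}
They have the following property. Let $t$ be supported in the interior of $K$, and let it be a strain on every ball in some $U_\delta$. Then $\deg(b(t)^2)\to B(t,t)$ as $k\to\infty$, and the function with value $\rho_i(t)/\vol C_i$ on $C_i$ converges uniformly to $Dt$.
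\end{lem}

\begin{proof}
The sites near $M$ contribute exactly zero, and the others are handled by Taylor expansion. The details are in Appendix \ref{App:Lattice}.
\end{proof}

\subsection{Proof of the estimate for nets}

\begin{proof}[Proof of Theorem \ref{Thm:Estimate}]
We may assume that $\varphi$ has compact support. Choose $K$ so large that the supports of $t$ and $\varphi$ lie in its interior. Put $t'=t-\varphi\,\Id$, so that Lemma \ref{Lem:Lattice} applies to $t'$. We abbreviate $b=b(t')$ and $\rho_i=\rho_i(t')$.

First we correct $b$ so that it lies in $\mathcal B$. The derivative of $\vol P$ with respect to $h_i$ is $\vol C_i$. Differentiating again gives, for $i\ne j$,
\[
\deg(L^2x_ix_j)=2\kappa_{ij},\qquad \kappa_{ij}=\frac{\area(C_i\cap C_j)}{|f_i-f_j|}.
\]
For $\eta=\sum\eta_ix_i$ it follows from \eqref{Eq:Relations} that
\begin{align}\label{Eq:Laplace}
\deg(L^2\eta x_i)=2\sum_j\kappa_{ij}(\eta_j-\eta_i).
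\end{align}
This is the Laplacian of a connected graph, and $\sum\rho_i=\deg(bLx_0)=0$. So we can choose $\eta$ such that \eqref{Eq:Laplace} equals $\rho_i$ for all $i$. Then $b-L\eta\in\mathcal B$ and
\[
\deg\big((b-L\eta)^2\big)=\deg(b^2)+E,\qquad E=-\sum_i\rho_i\eta_i=2\sum_{\{i,j\}}\kappa_{ij}(\eta_j-\eta_i)^2.
\]
For large $k$, the element $a$ of Lemma \ref{Lem:Class} satisfies $\deg(a(b-L\eta))=\omega[t']=\ell(p^k)$. The Cauchy--Schwarz inequality on $\mathcal B$ yields
\begin{align}\label{Eq:CS}
\ell(p^k)^2\le W(p^k)\,\big(\deg(b^2)+E\big).
\end{align}

Next we bound $E$. By the form of $D$ we can write $Dt=\dv G$, where $G$ is a fixed linear function of $\nabla t$. Put $G'=G-2\nabla\varphi$, so that $\dv G'=Dt'$. Let $\tilde\rho_k$ be the piecewise constant function of Lemma \ref{Lem:Lattice}. The difference $\tilde\rho_k-Dt'$ has mean zero and tends to zero uniformly. Solve $\Delta\psi_k=\tilde\rho_k-Dt'$ on $K$ with vanishing normal derivative. Reflection in the walls and convolution with the periodic Green function show that $\nabla\psi_k\to0$ uniformly. Thus $G_k=G'+\nabla\psi_k$ has divergence $\tilde\rho_k$, is tangent to $\partial K$, and converges uniformly to $G'$.

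Let $J_{ij}$ be the flux of $G_k$ from $C_i$ into $C_j$, and let $\nu$ be the unit normal of their common face. Then $\sum_jJ_{ij}=\rho_i$, and hence $E=\sum_{\{i,j\}}J_{ij}(\eta_j-\eta_i)$. Two applications of the Cauchy--Schwarz inequality give
\[
2E\le\sum_{\kappa_{ij}>0}\frac{J_{ij}^2}{\kappa_{ij}}
\le\sum_{\{i,j\}}|f_i-f_j|\int_{C_i\cap C_j}\ip{G_k}{\nu}^2
=\int_{\operatorname{int}K}\nabla^2u_k(G_k,G_k).
\]
Both sums run over unordered pairs, and $\nabla^2u_k$ is the distributional Hessian. This is a positive semidefinite measure. Its mass is bounded, because the gradients of $u_k$ are bounded. By \eqref{Eq:Paraboloid} it converges weakly to $\Id$ times Lebesgue measure. Since $G'$ is supported in the interior of $K$, we obtain $\limsup E\le\frac12\int|G'|^2$.

Now \eqref{Eq:CS} and Lemma \ref{Lem:Lattice} show that
\[
\limsup_{k\to\infty}\frac{\ell(p^k)^2}{W(p^k)}\le B(t',t')+\frac12\int|G'|^2.
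\]
It remains to restore the term $\varphi\,\Id$. By \eqref{Eq:BD},
\[
B(t,t)=B(t',t')-2\int\ip{G'}{\nabla\varphi}-2\int|\nabla\varphi|^2
=B(t',t')+\frac12\int|G'|^2-\frac12\int|G|^2.
\]
So the bound equals $B(t,t)+\frac12\int|G|^2$, which is at most $C\int|\nabla t|^2$.
\end{proof}

\section{The limit surface}\label{Sec:Proof}

\begin{lem}\label{Lem:Fredholm}
Let $t^0$ be a tensor field near $M$ with $\sigma[t^0]=0$ for every isothermic stress $\sigma$ on $M$. Then there are $Y$ and $\varphi$ such that $t^0+\df Y+\varphi\,\Id$ vanishes at every point of $M$.
\end{lem}

\begin{proof}
We mark the trace-free tangential part of a tensor by $^\circ$. The operator $Z\mapsto(\df Z)^\circ$ on tangent fields is elliptic. Its image is the orthogonal complement of the finite-dimensional space $\mathcal T$ of trace-free and divergence-free tensors.

Project the tensors $\psi\,\II^\circ$, for $\psi\in C^\infty(M)$, orthogonally to $\mathcal T$. They form a subspace whose orthogonal complement in $\mathcal T$ consists of the isothermic stresses. By assumption, the projection of $(t^0)^\circ$ lies in this subspace. So $(t^0)^\circ-\psi\,\II^\circ+(\df Z)^\circ=0$ for some $\psi$ and $Z$.

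Let $Y$ extend $Z+\psi n$. Then the tangential part of $t^0+\df Y$ is a multiple of the metric, and we remove it by the choice of $\varphi$. What remains along $M$ has the form $Z'\odot n$ for a vector field $Z'$. We remove it by subtracting from $Y$ the product of $Z'\circ\pi$ and the signed distance to $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By Theorem \ref{Thm:Positive} we can scale the stresses such that $|p^k|=1$ in a fixed norm on $H_1(M)^6$. By Lemma \ref{Lem:Seifert} the numbers $W(p^k)$ are then bounded. Let $p$ be the limit of a subsequence. Let $\mathcal P$ be the vector space of periods of isothermic stresses on $M$, which at this point might be zero. We claim that $p\in\mathcal P$.

Otherwise there are closed forms $\alpha_a$ such that the function $\ell$ of \eqref{Eq:Test} vanishes on $\mathcal P$ and $\ell(p)=1$. By Lemma \ref{Lem:Fredholm}, some $\hat t=t^\alpha+\df Y+\varphi\,\Id$ vanishes on $M$. Let $\chi_s$ be a smooth function that is supported in $U_{2s}$, equals one on $U_s$, and has gradient $O(1/s)$. On $U_{2s}$ we have $\hat t=O(s)$. So the gradient of $\chi_s\hat t$ is bounded independently of $s$, and
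\[
\int|\nabla(\chi_s\hat t)|^2=O(s).
\]
Theorem \ref{Thm:Estimate} gives $1=\ell(p)^2=O(s)$ for all small $s$. This contradiction proves the claim. Since $p\ne0$, the surface $M$ is isothermic.

It also follows that $M$ has positive genus, so it has an open set without umbilics. On this set any two isothermic stresses are pointwise proportional. The quotient of their quadratic differentials is real there, and hence constant. So $\mathcal P$ is a line. Every subsequential limit of the $p^k$ is one of its two unit vectors, and a choice of signs makes the whole sequence converge.
\end{proof}

\section{Conclusion}

We showed that the discrete isothermic condition restricts the shape of a closed embedded Delaunay net even when only positions are compared. A smooth surface that is not isothermic cannot be approximated uniformly by such nets of vanishing mesh size, nor by smooth embedded isothermic surfaces (Theorem \ref{Thm:Main}). The different discretizations are handled together through their stresses (Lemma \ref{Lem:Stress}). The linking number of a stress is positive (Theorem \ref{Thm:Positive}), and it takes the place of bounds on curvature and mesh regularity (Theorem \ref{Thm:Estimate}).

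The argument uses periods to normalize the stresses, and so it is global. We do not know whether the limit theorem has an analog for patches with boundary, or for checkerboard patterns whose radii or stresses are multivalued.

\appendix

\section{Proof of Lemma \ref{Lem:Lattice}}\label{App:Lattice}

\begin{proof}
Call two sites neighbors if their facets meet in $P'$. Neighbors have distance $O(\eps)$. Let $q\in A^2$, and let $i$ be a site whose cell misses $\partial K$. Multiplying the linear relations by $qx_i$ gives
\begin{align}\label{Eq:Balance}
\sum_{j\ne i}\deg(qx_ix_j)(f_j-f_i)=0,\qquad
\deg(qLx_i)=\sum_{j\ne i}\deg(qx_ix_j)(h_j-h_i).
\end{align}
In particular, for $\xi\in A^1$ and a site $i$ away from $\partial K$, the function $e\mapsto\deg(\xi x_ix_e)$ is an equilibrium stress on $i$ and its neighbors. Such a stress vanishes on strains. Hence
\begin{align}\label{Eq:Local}
b(t)\,x_i=0\quad\text{if $t$ is a strain on a ball containing $f_i$ and its neighbors.}
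\end{align}

Now consider a site $i$ around which the power diagram is that of the lattice. There $P$ is simple, so $P'$ has the same combinatorics. The degree of a monomial of order four containing $x_i$ is computed by removing repeated factors with the linear relations. It depends only on the positions of $i$ and its neighbors. A linear map of all normals divides degrees by the absolute value of its determinant. So these degrees are translation invariant and proportional to $\eps^{-3}$, and they make sense on the whole lattice $\eps\Lambda$. Since $h_j=|f_j|^2/2$, the equations \eqref{Eq:Balance} give
\begin{align}\label{Eq:Trace}
\deg(qLx_i)=\frac12\sum_{j\ne i}\deg(qx_ix_j)\,|f_j-f_i|^2.
\end{align}

Up to sign there are seven vectors $d\in\Lambda$ joining neighbors. Let $e$ be the edge from $f_i$ to $f_i\pm\eps d$, and expand $t$ about $f_i$. Every tensor field that is affine in $x$ is a strain, so by \eqref{Eq:Local} the terms of order zero and one do not contribute to $\deg(b(t)x_e)$. On a nearby edge, the quadratic term has a value of order $\eps^4$ and the remainder has a value $O(\eps^5)$. Therefore
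\[
\deg(b(t)x_e)=\eps\,D_dt(f_i)+O(\eps^2),
\]
where $D_d$ is a homogeneous second order operator with constant coefficients. By \eqref{Eq:Local} it annihilates strains. We define
\[
B(t,t')=\int\sum_dt'(d,d)\,D_dt,\qquad Dt=\sum_d|d|^2D_dt.
\]
On the full lattice we have $t'_e=\eps^2t'(f_i)(d,d)+O(\eps^3)$. So $\deg(b(t)b(t'))$ is a Riemann sum for $B(t,t')$, up to an error $O(\eps)$. This shows that $B$ is symmetric. The first formula in \eqref{Eq:BD} follows by integration by parts, and the second holds by definition. Moreover \eqref{Eq:Trace} gives
\[
\rho_i(t)=\eps^3Dt(f_i)+O(\eps^4),
\]
without error term if $t$ is a quadratic polynomial.

It suffices to prove the third formula for a quadratic polynomial $\varphi$ and $\eps=1$. For an edge $e=jl$ in direction $d$,
\[
(\varphi\,\Id)_e=\tfrac12|d|^2\big(\varphi(f_j)+\varphi(f_l)\big)+m_d,
\]
where $m_d$ depends only on $d$. We insert this into the finite sum
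\[
D(\varphi\,\Id)=\sum_e(\varphi\,\Id)_e\deg(Lx_ix_e).
\]
By translation invariance, the coefficient of $m_d$ is $\sum_j\deg(Lx_jx_e)$ for one fixed edge $e$. This is zero by \eqref{Eq:Relations}. For the other terms we use \eqref{Eq:Trace} with $q=Lx_i$ at each site $j$, and then \eqref{Eq:Laplace}. Their sum is
\[
\sum_j\varphi(f_j)\deg(L^2x_ix_j)=2\sum_j\kappa_{ij}\big(\varphi(f_j)-\varphi(f_i)\big).
\]
The face $C_i\cap C_j$ is centrally symmetric about the midpoint of $ij$. So the last sum is the flux of the affine field $\nabla\varphi$ out of $C_i$. Since $\vol C_i=1$, we obtain $D(\varphi\,\Id)=2\Delta\varphi$.

Finally let $t$ be as in the lemma, and let $k$ be large. By \eqref{Eq:Local}, the sites in $U_{\delta/2}$ have $b(t)x_i=0$. They have $\rho_i(t)=0$, and their edges do not contribute to $\deg(b(t)^2)=\sum_et_e\deg(b(t)x_e)$. The functions $D_dt$ vanish on $U_\delta$ as well. Near $\partial K$ the field $t$ is zero. All remaining sites are surrounded by the undisturbed lattice, and their cells have volume $\eps^3$. The expansions above apply to them and prove both limits.
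\end{proof}

\section{Some Theorems}

Let $P'=\{y\in\R^4:\ip{v_\mu}{y}\le h_\mu\}$ be a simple polytope in which every inequality defines a facet. Among polytopes with the same normal fan, the volume is a homogeneous quartic polynomial in the support numbers. Let $A$ be the ring of polynomials in $x_\mu=\partial/\partial h_\mu$, modulo those that annihilate the volume polynomial. For $q\in A^4$, let $\deg q$ be the result of applying $q$ to the volume polynomial. By construction, the pairings $A^m\times A^{4-m}\to\R$ are perfect. If four distinct facets meet, the product of their generators has degree $1/|\det|$, with the determinant taken of their normals.

\begin{satz}[McMullen \cite{McM}, in the form of Timorin \cite{Tim}]\label{Thm:McMullen}
The relations of $A$ are generated by the four components of $\sum v_\mu x_\mu$ and by the products of generators whose facets have no common point. Let $L=\sum h_\mu x_\mu$ be formed with the support numbers of any polytope with the normal fan of $P'$. If $b\in A^2$ is nonzero and $Lb=0$, then $\deg(b^2)>0$.
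\end{satz}

\begin{satz}[{Izmestiev \cite[Appendix]{Izm}}]\label{Thm:Izmestiev}
Consider the convex polytopes in $\R^d$, simple or not, that have exactly a given set of facet normals. Their volume is a $C^2$ function of the support numbers. The kernel of its Hessian is the $d$-dimensional space of translations.
\end{satz}

The last statement is the displacement rule \cite{Bet,FS,McW}, see also \cite[Proposition 4.4]{Links}. We include the proof to fix the normalization. For a pair $e$ of facets that meet, let $v_e$ be the pair of their normals, $\cone(e)$ the cone they span, and $|v_e|$ the area of their parallelogram.

\begin{satz}\label{Thm:Displacement}
Suppose that $w\in\R^4$ lies in no proper subspace spanned by facet normals. Then for all $a,a'\in A^2$,
\[
\deg(aa')=\sum_{w\in\cone(e)-\cone(e')}\deg(ax_e)\deg(a'x_{e'})\,|\det(v_e,v_{e'})|.
\]
\end{satz}

\begin{proof}
Let $P_1$ and $P_2$ have the normal fan of $P'$, and let $L_1,L_2$ be their classes. Write a point of $P_1+P_2$ as $y_1+y_2$ with $y_m\in P_m$ and $\ip{w}{y_1}$ maximal. Let $F_m$ be the face that contains $y_m$ in its relative interior. Maximality holds exactly if $w$ lies in the difference of the normal cones of $F_1$ and $F_2$. By the choice of $w$, these cones then span $\R^4$. So $F_1$ and $F_2$ have no common direction, and the maximizer is unique. Hence the corresponding sums $F_1+F_2$ tile $P_1+P_2$.

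Apply this to $s_1P_1+s_2P_2$ and compare the coefficients of $s_1^2s_2^2$ in the volume. We obtain
\[
\tfrac14\deg(L_1^2L_2^2)=\sum_{w\in\cone(e)-\cone(e')}\area(F_e)\area(F_{e'})\,\frac{|\det(v_e,v_{e'})|}{|v_e||v_{e'}|},
\]
where $F_e\subset P_1$ and $F_{e'}\subset P_2$ are the corresponding two-dimensional faces. We have $\area(F_e)=\frac12|v_e|\deg(L_1^2x_e)$, and likewise for $F_{e'}$. This is the claim for $a=L_1^2$ and $a'=L_2^2$. Such squares span $A^2$, because $L_1$ and $L_2$ range over an open subset of $A^1$.
\end{proof}

\end{document}
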